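# The rotation is free: Procrustes matching at the sharp threshold in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two correlated Gaussian clouds of n points in ℝ^d differ by an unknown permutation and an unknown orthogonal map. We give a polynomial-time algorithm that recovers the permutation as reliably as the optimal estimator that is told the map. This holds for every d → ∞ and every correlation bounded away from zero. It answers a question of Wang, Wu, Xu and Yolou, and it determines the sharp threshold when d is of order log n.

## 1. Problem and results

Let x_i, z_i (1 ≤ i ≤ n) be independent N(0, I_d) vectors. For an unknown permutation π\* and an unknown orthogonal matrix Q, we observe the x_i and

$$y_{\pi^*(i)}=Q^\top(\rho x_i+s z_i),\qquad s=\sqrt{1-\rho^2}.$$

The task is to recover π\*. It is equivalent to matching the two Gram matrices, the *dot-product model* of [2]. The noise level and the mutual information of a matched pair are

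$$\sigma=\frac s\rho,\qquad J=\frac d2\log\frac1{1-\rho^2}=\frac d2\log(1+\sigma^{-2}).$$

For a matrix R, let LAP(R) be a permutation maximizing Σ_i ⟨x_i, R y_{π(i)}⟩. This is a linear assignment problem. The *oracle* LAP(Q) maximizes the probability of exact recovery when π\* is uniform and Q is known.

### Best previous results

**Known rotation.** Dai, Cullina and Kiyavash [4, Theorems 1 and 2] proved the following; see also [5].

> **(DCK)** If J − 2 log n → ∞, the oracle succeeds with probability 1 − o(1). If d → ∞ and J ≤ (2 − ε) log n for a fixed ε > 0, every estimator succeeds with probability o(1) for uniform π\*.

**Low dimension.** For d = o(log n), Wang, Wu, Xu and Yolou [2] showed that exact recovery is possible when σ = o(n^{−2/d}). Almost exact recovery, meaning o(n) errors, is possible when σ = o(n^{−1/d}). Their algorithm is polynomial only for fixed d, and they asked for a polynomial-time algorithm attaining these thresholds when d grows. Gong and Li [3] gave one for d = O(log n) that requires σ to be smaller by a factor d³. They asked whether there is an information–computation gap.

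**High dimension.** Improving on [9], Niu, Schramm and Xu [6] gave a polynomial-time algorithm for d ≥ (log n)^C and ρ² > √α, where α ≈ 0.338 is Otter's constant. They also showed that ρ² ≥ C max{(log n)/d, √((log n)/n)} suffices with unlimited computation. Huang, Jiao, Li and Li [7] handled every fixed ρ > 0 for spherical random geometric graphs, a closely related model with coarser observations, provided d ≥ (log n)^{L(ρ)}.

Thus no efficient algorithm was known to reach the threshold in any growing dimension. For d of order log n, to our knowledge, the sharp constant was unknown even with unlimited computation.

### What is new

"Whp" means with probability 1 − o(1). We count real arithmetic operations and treat singular value decompositions as exact.

**Theorem.** Fix ρ₀ ∈ (0,1). There is a randomized algorithm, given only the two clouds and ρ₀ and running in time n^{C(ρ₀)}d, with the following guarantees. They hold for all sequences d → ∞, ρ ∈ [ρ₀,1), π\* and Q.

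- **(a)** It outputs π̂ such that P(LAP(Q) = π\* and π̂ ≠ π\*) → 0.
- **(b)** It also outputs π̂₁, which has o(n) errors whp if (J − log n)/√d → ∞.
- **(c)** If d ≤ (log n)^{40}, it outputs Q̂ with ‖Q̂ − Q‖ ≤ σd^{−10} + n^{−10} whp.
- **(d)** If d = o(log n), its running time is O(n³).

This has four consequences.

1. By (a) and (DCK), exact recovery takes polynomial time when J − 2 log n → ∞, and is impossible when J ≤ (2 − ε) log n. Between these conditions the algorithm still matches the oracle.
2. If σ = o(n^{−a/d}), then J ≥ a log n + ω(d). Taking a = 2 and a = 1 answers the question of [2] for both thresholds, and removes the factor d³ of [3].
3. For every fixed ρ ∈ (0,1), the statistical and computational thresholds for exact recovery coincide, at
$$d=(4+o(1))\,\frac{\log n}{\log(1/(1-\rho^2))}.$$
4. Part (c) has no condition on J. The rotation can be recovered even when the points cannot be matched.

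### Method and credit

A similar model appears in the work of Li, de Kerret, Gesbert and Gresset [1] on distributed precoding. There, transmitters hold correlated copies of a random matrix, and each applies a zero-forcing map to its own copy. The *cross-trace* of two outputs has a deterministic equivalent, which is found by concentration of quadratic forms and by discarding low-rank perturbations. That equivalent then guides the design of the local maps.

The two clouds are likewise correlated copies, and we prove two estimates of a similar kind. Lemma 3 tracks the cross-trace through an adaptive zero-forcing iteration, in which the dependence on earlier rounds is a low-rank perturbation. Lemma 5 is a deterministic equivalent for two correlated moment tensors, uniform over the matrix that links them. It turns a weak guess of Q into a precise estimate without matching any points. This is what lets us reach the threshold.

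Guessing a few seeds and growing the number of features is due to Ding and Li [8], and is also used in [7]. The selection and clean-up in Section 6 follow the pattern of [6, 7]. The cycle computation in Section 5 builds on [4, 5].

## 2. Conventions and tools

We write ‖·‖ for the operator norm and ‖·‖_F for the Frobenius norm. P_U is the orthogonal projection onto U, and P_U^⊥ = I − P_U. A *frame* is a matrix with orthonormal columns. We write polar(H) for a frame O with H = O(HᵀH)^{1/2}. Constants may depend on ρ₀ unless called absolute, and n is large.

The algorithm is equivariant in law under relabelling and rotating the second cloud, apart from arbitrary choices that do not affect the proofs. So **in the analysis π\* = id and Q = I**. Let X, Y, Z be the n × d matrices with rows x_i, y_i, z_i. By passing to subsequences, we may treat each parameter range separately.

We use standard Gaussian and Bernstein concentration, the Gaussian Poincaré inequality, and three further facts.

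- **Hanson–Wright.** For a standard Gaussian vector g, |gᵀMg − tr M| ≤ C(‖M‖_F √t + ‖M‖t) with probability at least 1 − 2e^{−t}.
- **Hypercontractivity.** A polynomial f of degree q in Gaussian variables satisfies E f⁴ ≤ 9^q (E f²)².
- **Yurinskii's coupling** [11, Chapter 10, Theorem 10]. Let S be a sum of independent centred vectors ξ_i ∈ ℝ^ν, and put b = νε^{−3} Σ E|ξ_i|³. Then S can be coupled to a centred Gaussian vector G with the same covariance so that P(|S − G| > 3ε) ≤ Cb(1 + |log b|/ν).

The next two lemmas are standard; see [12] and [10] respectively.

**Lemma 1.** If P is symmetric and P ⪰ λI with λ > 0, then ‖polar(P+E) − I‖ ≤ 2‖E‖/λ.

*Proof.* Write P + E = OR with O orthogonal and R ⪰ 0. Since R = (P+E)ᵀO, we have P(O−I) + (O−I)R = E − EᵀO. Hence O − I = ∫₀^∞ e^{−tP}(E − EᵀO)e^{−tR} dt. ∎

**Lemma 2.** Make a fixed number of adaptive queries, each revealing (Xv, Yv) for some v ∈ ℝ^d or (Xᵀu, Yᵀu) for some u ∈ ℝⁿ. Let V and U be the spans of the two kinds of query. Conditionally on all queries and answers, (P_U^⊥ X P_V^⊥, P_U^⊥ Y P_V^⊥) has the law of the same projections of a fresh copy of (X,Y).

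*Proof.* Equivalently, we query the independent matrices X and Z. Use induction. Given the past, the next query is fixed. Its answer is a known term plus at most one row or column, in a suitable orthonormal basis, of each remaining standard Gaussian block. That row or column is independent of the rest of the block. ∎

## 3. Amplifying a weak alignment

Put γ = ρ₀⁴/1000, δ = 1/250 and N = min(n,d). Let k₀ ≥ 2/γ be a large constant, fixed in Proposition 4, and set

$$k_{t+1}=\binom{k_t}{2},\qquad p_t=\gamma2^{-t-1}.$$

Let L be the last index with k_L ≤ N^{1/10}, and put K = k_L. Then K ≥ N^{1/20} and L ≤ log N. Also k_{t+1} ≥ 2k_t, so p_t ≥ 1/k_t ≥ N^{−1/10} for t ≤ L.

**Starts.** We use one d × k₀ frame A₀ and a list of frames B₀.

- If 4^d > n, let A₀ = polar[x₁,…,x_{k₀}]. Let B₀ = polar[y_{j₁},…,y_{j_{k₀}}] range over all tuples of distinct indices. The points used are called *seeds*.
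- If 4^d ≤ n, fix any A₀ and draw 4^{dk₀} independent uniform frames B₀. There are no seeds.

Whp some start is *good*, meaning that tr(A₀ᵀB₀) ≥ ρ₀k₀/2. In the first case take the true tuple, whose trace is ρk₀ + o(1) by the law of large numbers.

In the second case, the set of frames is covered by 3^{dk₀} Frobenius balls of radius √k₀ centred at frames. So each draw has probability at least 3^{−dk₀} of satisfying ‖A₀ − B₀‖_F² ≤ k₀, that is, tr(A₀ᵀB₀) ≥ k₀/2. Take the first such draw, which is independent of the data.

**Iteration.** Independently in each cloud, give each non-seed point label t with probability p_t for 0 ≤ t < L, and label ∗ otherwise. Let S_t and S′_t be the index sets with label t in the two clouds. Define f(u) = (u_a u_b)_{a<b}.

Given the d × k_t frame A_t, let F_t be the n × k_{t+1} matrix with rows

$$(F_t)_i=\mathbf 1\{i\in S_t\}\,\frac{f(A_t^\top x_i)}{\sqrt{p_tn}},$$

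and set

$$H_t=d^{-1/2}(I-A_tA_t^\top)X^\top F_t,\qquad A_{t+1}=\operatorname{polar}(H_t).$$

The factor I − A_tA_tᵀ zero-forces the directions just used. For each start, compute G_t, H′_t and B_{t+1} in the same way from Y, S′_t and B_t.

In the rest of this section we follow the good start and write τ_t = tr(A_tᵀB_t). We condition on labels such that, for all t < L,

$$|S_t|,\ |S_t'|=p_tn+O(n^{0.6}),\qquad |S_t\cap S_t'|=p_t^2n+O(n^{0.6}).$$

This holds whp by Hoeffding's inequality.

**Lemma 3.** There is an absolute constant C₁ such that, for each t < L, with probability 1 − O(N^{−1/2}),

$$\tau_{t+1}\ \ge\ \tfrac12p_t\rho^3\tau_t^2-C_1k_t .$$

*Proof.* Drop the index t and write k′ = k_{t+1} ≤ N^{0.1}. All constants in this proof are absolute. Each probabilistic estimate follows from Chebyshev's inequality and fails with probability O(N^{−1/2}).

*Step 1: the features.* The points x_i with i ∈ S are independent of A. For a standard Gaussian u, we have E f(u)f(u)ᵀ = I. So FᵀF has mean (1 + O(N^{−0.3}))I, and the variances of its entries sum to O(k′²/(pn)) = O(N^{−0.7}). The same holds for G. Therefore

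$$\|F^\top F-I\|+\|G^\top G-I\|=O(N^{-0.1}).\tag{1}$$

Only indices in S ∩ S′ contribute to tr(FᵀG). The corresponding pairs (x_i,y_i) are independent of (A,B). Put Ω = AᵀB, so that ‖Ω‖_F² ≤ k. Wick's formula gives

$$\mathbb E\big[\langle f(A^\top x_i),f(B^\top y_i)\rangle\mid A,B\big]
=\rho^2\sum_{a<b}(\Omega_{aa}\Omega_{bb}+\Omega_{ab}\Omega_{ba})\ge\tfrac12\rho^2(\tau^2-k).$$

This mean is at most k′ in absolute value, and |S ∩ S′|/(pn) = p + O(N^{−0.3}). The conditional variance of tr(FᵀG) is O(k′²/(pn)). Hence

$$\operatorname{tr}(F^\top G)\ge\tfrac12p\rho^2\tau^2-O(k).\tag{2}$$

*Step 2: normalization.* Condition on A and on the Aᵀx_i for i ∈ S. This fixes F. In an orthonormal basis of the complement of A, the matrix H then has d − k independent N(0, FᵀF/d) rows.

On (1), the variances of the entries of HᵀH sum to O(k′²/d). So ‖HᵀH − I‖ = O(N^{−0.1}), and hence ‖A_{t+1} − H‖ = O(N^{−0.1}). The same holds for H′. Since k′ ≤ N^{0.1},

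$$\tau_{t+1}=\operatorname{tr}(H^\top H')+O(1).\tag{3}$$

*Step 3: the past has low rank.* Apply Lemma 2 to the following queries, in the order in which the algorithm produces them:

- the coordinate vectors of the seeds;
- the columns of A_r and B_r for r ≤ t;
- the columns of F_r and G_r for r < t.

The answers determine F and G. Both U and V have dimension at most 2(k₀ + … + k_t) ≤ 4k. Put

$$\bar H=d^{-1/2}P_V^\perp X^\top P_U^\perp F,\qquad \bar H'=d^{-1/2}P_V^\perp Y^\top P_U^\perp G.$$

Conditionally, in an orthonormal basis of V^⊥, the row pairs of these matrices are independent copies of d^{−1/2}(FᵀP_U^⊥a, GᵀP_U^⊥b). Here a and b are ρ-correlated standard Gaussian vectors in ℝⁿ. On (1), the same variance bound O(k′²/d) shows that both matrices have norm at most 2, and that

$$\operatorname{tr}(\bar H^\top\bar H')=\rho\Big(1-\frac{\dim V}d\Big)\operatorname{tr}(F^\top P_U^\perp G)+O(1)=\rho\operatorname{tr}(F^\top G)+O(k).\tag{4}$$

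Because V contains the columns of A, the matrix

$$\sqrt d\,(H-\bar H)=(P_V-AA^\top)X^\top F+P_V^\perp X^\top P_UF$$

has rank at most 8k. The same holds for the second cloud. The four matrices $H,H',\bar H,\bar H'$ all have norm at most 2, and |tr M| ≤ rank(M)‖M‖ for every square M. So

$$\operatorname{tr}(H^\top H')=\operatorname{tr}(\bar H^\top\bar H')+O(k).$$

Combine this with (2), (3) and (4). ∎

**Proposition 4.** If k₀ = k₀(ρ₀) is large enough, then whp the good start gives tr(A_LᵀB_L) ≥ K^{1−δ}.

*Proof.* Whp Lemma 3 holds in all L rounds. Put b_t = p_tρ₀³/4 and w = γρ₀⁴/16. Choose k₀ so that (k₀/4)^{−δ} ≤ w and k₀^{1−2δ} ≥ C₁. Since k_{t+1}/4 ≥ (k_t/4)², we have w^{2^t} ≥ k_t^{−δ}.

We claim that b_tτ_t/k_t ≥ w^{2^t}. This holds for t = 0 because the start is good. If it holds at t, then b_tτ_t² ≥ k_t^{2−2δ} ≥ C₁k_t. Lemma 3 then gives τ_{t+1} ≥ b_tτ_t². Using b_{t+1} = b_t/2 and k_{t+1} ≤ k_t²/2, we get

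$$\frac{b_{t+1}\tau_{t+1}}{k_{t+1}}\ge\Big(\frac{b_t\tau_t}{k_t}\Big)^2,$$

which proves the claim. Take t = L and use b_L ≤ 1. ∎

## 4. Recovering the rotation

In Sections 4 and 5 we assume d ≤ (log n)^{40}. Thus d = n^{o(1)} and K ≤ d ≤ K^{20}.

Let m = 100 and q = 101. Let h(x) be the symmetric tensor of order q defined by ⟨h(x), u^{⊗q}⟩ = He_q(⟨x,u⟩)/√(q!) for unit vectors u, where He_q is the monic Hermite polynomial. Put

$$T=n^{-1/2}\sum_ih(x_i),\qquad T'=n^{-1/2}\sum_jh(y_j).$$

These sums do not depend on the order of the points. View them as d × d^m matrices, and define for M ∈ ℝ^{d×d}

$$\Psi(M)=T\,M^{\otimes m}\,T'^\top .$$

**Algorithm.** Among the candidates M = A_LB_Lᵀ from all starts, choose one maximizing tr(MᵀΨ(M)). Then apply M ← polar(Ψ(M)) a total of 1 + ⌈10 log₂ n⌉ times. Call the result Q̂.

Write r = ρ^q and κ = r/q!. The algorithm does not use these numbers.

**Lemma 5.** Whp, for both k = K and k = d, and for every M with ‖M‖ ≤ 1 and rank M ≤ k,

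$$\|\Psi(M)-\kappa(\operatorname{tr}M)^mI\|\le2k^{m-1}.\tag{5}$$

Moreover, whp

$$\|\Psi(I)-rTT^\top\|\le s\,d^{m/2+2}.\tag{6}$$

*Proof. Gaussian replacement.* Let P_sym be the projection onto symmetric tensors. For unit vectors u and v, Hermite orthogonality gives

$$\mathbb E\,\langle h(x_i),u^{\otimes q}\rangle\langle h(y_i),v^{\otimes q}\rangle=(\rho\langle u,v\rangle)^q.$$

Consequently T and W = (T′ − rT)/√(1−r²) are centred and uncorrelated, and each has covariance P_sym.

The pair (T,W) is n^{−1/2} times a sum of n independent vectors. Their coordinates are polynomials of degree q with variance at most 1. By hypercontractivity, Yurinskii's coupling applies with ε = n^{−1/10} and b ≤ d^{O(1)}n^{−1/5} = o(1), uniformly in ρ.

By Markov's inequality, whp all the tensors involved have Frobenius norm at most d^q. The coupling therefore changes TWᵀ, and Ψ(M) for all ‖M‖ ≤ 1, by o(1). So we may estimate these quantities with T and W replaced by independent N(0, P_sym) tensors.

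*The mean.* For unit vectors u and v,

$$u^\top\Psi(M)v=\langle T,(uv^\top\otimes M^{\otimes m})T'\rangle .$$

Its mean is r·tr(P_sym(uvᵀ ⊗ M^{⊗m})). Expand P_sym as the average of the q! permutations of the tensor factors. Each permutation contributes a product of traces, one for each cycle. The identity contributes ⟨u,v⟩(tr M)^m.

Any other permutation has at most m cycles. The cycle containing the first factor contributes at most 1 in absolute value. Each other cycle contributes some tr(M^ℓ), which is at most k in absolute value. So the mean is within k^{m−1} of κ(tr M)^m⟨u,v⟩.

*Uniformity.* The matrix uvᵀ ⊗ M^{⊗m} has norm at most 1 and Frobenius norm at most k^{m/2}. By Hanson–Wright and d ≤ k^{20}, the deviation from the mean is at most

$$C(k^{50}d^{3/2}+d^3)=O(k^{80}),$$

except with probability 2exp(−d³).

The set of admissible triples (u,v,M) contains a d^{−2q}-net of size exp(O(d² log d)). A union bound covers the net. Moving to the nearest net point changes uᵀΨ(M)v and κ(tr M)^m⟨u,v⟩ by O(1). This proves (5).

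*Proof of (6).* We have Ψ(I) − rTTᵀ = √(1−r²)·TWᵀ and 1 − r² ≤ qs². In the Gaussian model each entry of TWᵀ has second moment at most d^m. So whp ‖TWᵀ‖ ≤ d^{m/2+3/2}, which gives (6). ∎

**Proof of Theorem (c).** Work on the events of Proposition 4 and Lemma 5. Because (5) is uniform in M, it applies to matrices computed from the same data.

*Selection.* Every candidate has rank K and norm 1, so (5) gives

$$\operatorname{tr}(M^\top\Psi(M))=\kappa(\operatorname{tr}M)^q+O(K^{100}).$$

The good candidate has (tr M)^q ≥ K^{q(1−δ)} = K^{100.596}. So the selected candidate has (tr M)^q ≥ K^{q(1−δ)}/2, and hence (tr M)^m ≥ K^{99.6}/2. By (5) and Lemma 1, the first update gives an orthogonal matrix within O(K^{−0.6}) = o(1) of I.

*Contraction.* The map 𝓡(M) = Ψ(M) − κ(tr M)^m I is a homogeneous polynomial of degree m. It is bounded by 2d^{m−1} on the unit ball. By polarization, its symmetric m-linear form has norm at most (m^m/m!)·2d^{m−1}. So 𝓡 is Cd^{m−1}-Lipschitz on that ball.

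Let M be orthogonal with θ = ‖M − I‖ ≤ 1/(2m), so that (tr M)^m ≥ d^m/2. Write

$$\Psi(M)=\Big[rTT^\top+\kappa\big((\operatorname{tr}M)^m-d^m\big)I\Big]+\big[\Psi(I)-rTT^\top\big]+\big[\mathcal R(M)-\mathcal R(I)\big].$$

The first bracket is symmetric. By (5) and (6), it equals κ(tr M)^m I + O(d^{m−1}), so it is at least κd^m I/4. Lemma 1 gives

$$\|\operatorname{polar}(\Psi(M))-I\|\le C\theta/d+Cs\,d^{-48}\le\tfrac12\big(\theta+s\,d^{-10}\big).$$

The condition θ ≤ 1/(2m) is preserved. Iterating gives ‖Q̂ − I‖ ≤ sd^{−10} + n^{−10}, and s ≤ σ. ∎

## 5. Matching when d ≤ (log n)^{40}

**Algorithm.** Compute

$$\hat\pi_1=\operatorname{LAP}(\hat Q),\qquad \tilde Q=\operatorname{polar}\Big(\sum_ix_iy_{\hat\pi_1(i)}^\top\Big),\qquad\hat\pi=\operatorname{LAP}(\tilde Q).$$

These are unchanged if y_i is replaced by ȳ_i = y_i/ρ = x_i + σz_i. Note that LAP(R) minimizes Σ|x_i − Rȳ_{π(i)}|². Whp all the norms |x_i|, |z_i| and |ȳ_i| are O(√(d + log n)) = n^{o(1)}.

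### 5.1 Stability of the assignment

For a cycle c = (i₁,…,i_ℓ) with ℓ ≥ 2, read indices cyclically and define

$$D^2=\sum_a|x_{i_a}-x_{i_{a+1}}|^2,\qquad g=\frac1D\sum_a\langle x_{i_a}-x_{i_{a+1}},z_{i_a}\rangle,\qquad \xi_c=\frac D{2\sigma}+g .$$

The variable g is standard Gaussian and independent of D. Call c *η-competitive* if ξ_c ≤ η√ℓ.

Suppose Rȳ_i = x_i + σ(z_i + e_i) with all |e_i| ≤ η. The e_i may depend on the data in any way. Reassigning each y_{i_a} to x_{i_{a+1}} lowers the objective Σ⟨x_i, Rȳ_{π(i)}⟩ by at least

$$D^2/2+\sigma Dg-\sigma D\eta\sqrt\ell=\sigma D\,(\xi_c-\eta\sqrt\ell).$$

So every nontrivial cycle of LAP(R), oriented in this way, is η-competitive. For R = I the decrease is exactly σDξ_c. Hence if the oracle succeeds, all ξ_c ≥ 0.

**Lemma 6.** There is β = β(ρ₀) ∈ (0,1/10) with the following property. Suppose J ≥ (2−β) log n, and let η > 0 be deterministic with dη² = o(log n). Then:

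1. Whp every η-competitive cycle has length 2, and there are at most n^{1/5} of them.
2. The probability that some 2-cycle has 0 ≤ ξ_c ≤ η√2 is at most ηn^{1/5}.

*Proof.* Let

$$\psi_\ell=\mathbb E\exp\Big(-\tfrac12\big(D/(2\sigma)-\eta\sqrt\ell\big)_+^2\Big).$$

The Gaussian tail bound shows that a given cycle is competitive with probability at most ψ_ℓ. Bounding the density of g gives P(0 ≤ ξ_c ≤ η√2) ≤ ηψ₂ for a 2-cycle.

For a, b ≥ 0, Cauchy–Schwarz gives (a−b)₊² ≥ a²/(1+η²) − b²/η². Diagonalizing the Laplacian of the cycle shows that D² has the law of Σ_{j=1}^ℓ 4 sin²(πj/ℓ)χ_j, where the χ_j are independent χ²_d variables. Therefore

$$\psi_\ell\le e^{\ell/2}\prod_j\Big(1+\frac{\sin^2(\pi j/\ell)}{\sigma^2(1+\eta^2)}\Big)^{-d/2}
\le\big(e(1+\eta^2)^d\big)^{\ell/2}\exp\Big(-J\sum_j\varphi_{\sigma^{-2}}\big(\sin^2(\pi j/\ell)\big)\Big),$$

where φ_a(t) = log(1+at)/log(1+a). By assumption, e(1+η²)^d = n^{o(1)}.

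For t ∈ [0,1], the value φ_a(t) is nondecreasing in a, because a/((1+a)log(1+a)) is decreasing. At a₀ = ρ₀²/(1−ρ₀²), the function φ_{a₀} is strongly concave on [0,1], with endpoint values 0 and 1. Since σ^{−2} ≥ a₀, there is c₀ = c₀(ρ₀) > 0 such that

$$\varphi_{\sigma^{-2}}(t)\ge t+c_0\,t(1-t).$$

For ℓ ≥ 3, we have Σ_j sin²(πj/ℓ) = ℓ/2 and Σ_j sin²(πj/ℓ)cos²(πj/ℓ) = ℓ/8. Choose β ∈ (0,1/10) so that (2−β)(1/2 + c₀/8) ≥ 1 + β. Then

$$\sum_{\ell\ge3}n^\ell\psi_\ell\le\sum_{\ell\ge3}n^{-(\beta-o(1))\ell}=o(1).$$

For ℓ = 2, we have n²ψ₂ ≤ n^{2+o(1)}e^{−J} ≤ n^{β+o(1)}. Both claims follow from Markov's inequality. ∎

**Lemma 7.** Whp, every involution π moving at most 2n^{1/5} points satisfies

$$\Big\|\operatorname{polar}\Big(\sum_ix_i\bar y_{\pi(i)}^\top\Big)-I\Big\|\le\sigma n^{-1/2+o(1)}.$$

*Proof.* The matrix equals Σ x_i x_{π(i)}ᵀ + σ Σ x_i z_{π(i)}ᵀ. The first sum is symmetric because π is an involution. The two sums are within n^{1/5+o(1)} of XᵀX and XᵀZ respectively. Whp XᵀX ⪰ 0.9nI and ‖XᵀZ‖ ≤ n^{1/2+o(1)}. Apply Lemma 1. ∎

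### 5.2 Proof of (a)

First suppose σ < n^{−3}. By (c), whp |Q̂ȳ_i − x_i| ≤ n^{−3+o(1)} for all i. Whp all distances between the x_i exceed n^{−5/2}, as the first coordinate alone shows. So π̂₁ = id. Lemma 7 and the same argument give π̂ = id. This proves both (a) and (b) in this case.

From now on σ ≥ n^{−3}, so (c) gives, whp,

$$\|\hat Q-I\|\le2\sigma d^{-10}.\tag{7}$$

If J < (2−β) log n, the oracle fails whp by (DCK), and (a) is immediate.

Otherwise apply Lemma 6 with η₁ = Cd^{−10}√(d + log n). This choice has dη₁² = o(log n) because d → ∞. By (7), it bounds the errors e_i for R = Q̂. So whp π̂₁ is an involution moving at most 2n^{1/5} points.

By Lemma 7, the errors e_i for R = Q̃ are then at most η₂ = n^{−1/3}. Apply Lemma 6 again with η₂. Whp every η₂-competitive cycle is a 2-cycle with ξ_c < 0. If the oracle succeeds there is no such cycle, and so π̂ = id. ∎

### 5.3 Proof of (b)

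Put Δ = min(J − log n, d), so that Δ/√d → ∞. Define

$$a_j=\min_{i\ne j}\frac{|\bar y_j-x_i|}{\sigma},\qquad \tilde a_j=\min(a_j,\sqrt{3d}),\qquad \bar e_j=2d^{-10}|\bar y_j|.$$

For i ≠ j, a Gaussian integral gives

$$\mathbb E\big[e^{-|\bar y_j-x_i|^2/(2\sigma^2)}\mid y_j\big]=e^{-J-|y_j|^2/2}.$$

Summing over i yields E exp(Δ + |y_j|²/2 − a_j²/2) ≤ 1. Now t₊ ≤ e^t, |y_j|² is χ²_d, and d/2 + Δ ≤ 3d/2. It follows that E(d/2 + Δ − ã_j²/2)₊ = O(√d).

Let c_{ij} = |Q̂ȳ_j − x_i|²/(2σ²). On (7), we have c_{jj} ≤ (|z_j| + ē_j)²/2, and c_{ij} ≥ ã_j²/2 − √(3d)·ē_j for i ≠ j. Thus c_{ij} − c_{jj} ≥ Δ − w_j for all i ≠ j, where

$$w_j=\Big(\frac d2+\Delta-\frac{\tilde a_j^2}2\Big)_++\sqrt{3d}\,\bar e_j+\frac12\big((|z_j|+\bar e_j)^2-d\big)_+ .$$

These variables are nonnegative, and E w_j = O(√d).

The total cost of π̂₁ is at most that of the identity. So its number of errors is at most Σ_j w_j/Δ. This bound has mean O(n√d/Δ) = o(n), and Markov's inequality finishes the proof. ∎

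## 6. Matching when d > (log n)^{40}

Here we show that exact recovery holds whp. This gives (a), and also (b) with π̂₁ = π̂. Note that now K ≥ (log n)². Let Γ and Γ′ be XXᵀ and YYᵀ with their diagonals set to zero, and let fix(π) be the number of fixed points of π.

**Algorithm.**

1. For each start, join i ∈ S_∗ to j ∈ S′_∗ if ⟨A_Lᵀx_i, B_Lᵀy_j⟩ ≥ K^{0.9}. Keep the isolated edges and extend them arbitrarily to a permutation.
2. Among these permutations, choose μ maximizing Φ(μ) = Σ_{i,l} Γ_{il}Γ′_{μ(i)μ(l)}.
3. Set π̂(i) = argmax_j Σ_l Γ_{il}Γ′_{j,μ(l)}.

**The good start gives at least (1−3γ)n fixed points.** Whp the set S = S_∗ ∩ S′_∗ has at least (1−3γ)n elements. Put u_i = A_Lᵀx_i for i ∈ S_∗ and v_j = B_Lᵀy_j for j ∈ S′_∗. Each of these vectors is standard Gaussian in ℝ^K, so whp all have squared norm at most 2K.

For i ∈ S, the pair (x_i,y_i) is independent of the frames and all other pairs. So if i ≠ j and one of them lies in S, then ⟨u_i,v_j⟩ is conditionally centred Gaussian, with variance |u_i|² or |v_j|². Whp all these inner products are O(√(K log n)) = O(K^{3/4}).

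By Hanson–Wright and Proposition 4, whp ⟨u_i,v_i⟩ ≥ ρK^{1−δ} − O(K^{3/4}) > K^{0.9} for all i ∈ S. So each (i,i) with i ∈ S is an isolated edge.

**The selected μ has at least (1−4γ)n fixed points.** It suffices to prove that whp

$$\max_\pi\big|\Phi(\pi)-\rho^2d\operatorname{fix}(\pi)^2\big|=o(n^2d).\tag{8}$$

For i ≠ l, the expectation E Γ_{il}Γ′_{ab} equals ρ²d if {a,b} = {i,l}, and is zero otherwise. So EΦ(π) = ρ²d·fix(π)² + O(nd).

Put Λ = n√(d(n+d)). As a function of (X,Z), the variable Φ(π) has gradient of norm O(‖Γ′‖_F‖X‖ + ‖Γ‖_F‖Y‖). We have E‖X‖⁴ = O((n+d)²) and E‖Γ‖_F² ≤ n²d, and hypercontractivity gives E‖Γ‖_F⁴ = O(n⁴d²). By the Poincaré inequality, Var Φ(π) = O(Λ²).

Let 𝒢 be the set of (X,Z) on which

$$\|X\|,\|Y\|\le2(\sqrt n+\sqrt d),\qquad \|\Gamma\|_F^2,\|\Gamma'\|_F^2\le n^2d\log n.$$

This set has probability 1 − o(1) and does not depend on π. The inequality ‖X₁X₁ᵀ − X₂X₂ᵀ‖_F ≤ (‖X₁‖ + ‖X₂‖)‖X₁ − X₂‖_F shows that Φ(π) is O(Λ√(log n))-Lipschitz on 𝒢.

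Extend Φ(π) from 𝒢 to the whole space with the same Lipschitz constant. By Chebyshev's inequality, a median of the extension lies within O(Λ) of EΦ(π). Gaussian concentration and a union bound over the n! permutations then bound all deviations, whp, by

$$O(\Lambda\sqrt n\log n)=O\Big(n^2d\,\log n\,\sqrt{1/n+1/d}\Big)=o(n^2d).$$

This proves (8).

**The last step corrects every error.** Given x_i and y_j, the terms Γ_{il}Γ′_{jl} with l ∉ {i,j} are independent. They have mean ρ⟨x_i,y_j⟩ and sub-exponential norm O(|x_i||y_j|). Whp, for all i and j, we have |x_i|², |y_j|² = (1+o(1))d and ⟨x_i,y_j⟩ = ρd·1{i=j} + O(√(d log n)). Bernstein's inequality gives, whp and uniformly in i and j,

$$\sum_l\Gamma_{il}\Gamma'_{jl}=nd\,\big(\rho^2\mathbf 1\{i=j\}+o(1)\big).\tag{9}$$

Given x_i, the sum Σ_l Γ_{il}⁴ is |x_i|⁴ times a sum of n − 1 fourth powers of independent standard Gaussians. By a fourth-moment bound, the latter sum exceeds 3.5n with probability O(n^{−2}). So whp Σ_l Γ_{il}⁴ ≤ 4nd² for every i, and likewise for Γ′.

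The set E of points moved by μ is μ-invariant and has at most 4γn elements. By Cauchy–Schwarz, Σ_{l∈E} Γ_{il}² ≤ 4√γ·nd, and likewise for Γ′. Replacing Γ′_{jl} by Γ′_{j,μ(l)} therefore changes (9) by at most

$$8\sqrt\gamma\,nd<\rho^2nd/3.$$

So j = i is the unique maximizer for every i, and π̂ = id. ∎

## 7. Running time and scope

There are at most min(n, 4^d)^{k₀} starts, and each costs n^{O(1)}d operations. This gives the polynomial bound.

If d = o(log n), there are n^{o(1)} starts. Each start and each tensor computation costs at most n·d^{O(1)}, so Q̂ is found in time n^{1+o(1)}. The two assignment problems cost O(n³). This proves (d) and completes the proof of the theorem. ∎

The constant k₀ is polynomial in 1/ρ₀ but very large. We have not optimized it or the tensor order, and the algorithm is not practical as stated. The theorem does not cover ρ → 0, where [7] gives low-degree evidence of a computational barrier in the graph model. For fixed d, a polynomial-time algorithm at the threshold was already given in [2].
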